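\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
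\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ovt}{\,\overline{\otimes}\,}
\newcommand{\actson}{\curvearrowright}

\title[Cartan subalgebras of Bernoulli crossed products]{Uniqueness of the Cartan subalgebra for Bernoulli actions of nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every countable nonamenable group $\Gamma$ and every nontrivial standard probability space $X_0$, the II$_1$ factor $L^\infty(X_0^\Gamma)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy. This confirms a conjecture of Popa. The proof combines a spectral gap argument with estimates for products of local random operators on $\ell^2\Gamma$. It uses no approximation or rigidity property of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

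A free ergodic probability measure preserving (p.m.p.) action $\Gamma\actson X$ of a countably infinite group gives a II$_1$ factor $L^\infty(X)\rtimes\Gamma$. The subalgebra $L^\infty(X)$ is a Cartan subalgebra: it is maximal abelian, and it is regular, meaning that its normalizer generates the factor. The inclusion carries the same information as the orbit equivalence relation of the action \cite{Sin55}. So a factor with only one Cartan subalgebra, up to unitary conjugacy, remembers that relation. Popa conjectured that this happens for all Bernoulli actions of all nonamenable groups; see \cite[Problem III]{Ioa18}.

Earlier results on the conjecture are of two kinds. Those of the first kind use rigidity of $\Gamma$ and apply to Cartan subalgebras which come from a group measure space decomposition. They cover property (T) groups, by Ioana \cite{Ioa11}, and product groups, by Ioana, Popa and Vaes \cite{IPV13}. Those of the second kind apply to all Cartan subalgebras and descend from the weak compactness method of Ozawa and Popa \cite{OP10}. They cover weakly amenable groups which have positive first $\ell^2$-Betti number \cite{PV14a}, are biexact \cite{PV14b}, or are properly proximal \cite{BIP21}. The last class is now known to contain all weakly amenable acylindrically hyperbolic groups \cite{OTY26}. Free products are treated in \cite{Ioa15}, by a reduction to \cite{PV14a}.

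The work closest to ours is that of Ding \cite{Din24}, who joined the two approaches. He considers a nonamenable i.c.c.\ group with Cowling--Haagerup constant $1$ and a diffuse base. He shows that every Cartan subalgebra arising from a free ergodic \emph{algebraic} action is unitarily conjugate to the canonical one \cite[Theorem 1.2]{Din24}. We remove all of these assumptions other than nonamenability, and so prove the conjecture.

\begin{thm}\label{thm: main}
Let $\Gamma$ be a countable nonamenable group, $(X_0,\mu_0)$ a standard probability space whose measure is not a point mass, and $\Gamma\actson (X,\mu)=(X_0^\Gamma,\mu_0^\Gamma)$ the Bernoulli action. Then every Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.
\end{thm}

Maximality of the subalgebra plays no role in the argument, which gives the following statement in terms of Popa's intertwining relation.

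\begin{thm}\label{thm: regular}
Let $\Gamma\actson X$ be as in Theorem~\ref{thm: main} and put $M=L^\infty(X)\rtimes\Gamma$. Every regular abelian von Neumann subalgebra $B\subset M$ satisfies $B\prec_M L^\infty(X)$.
\end{thm}

The hypothesis on $\Gamma$ is optimal. For infinite amenable $\Gamma$ the crossed product is the hyperfinite II$_1$ factor, which has uncountably many unitary conjugacy classes of Cartan subalgebras \cite{Pac85}. To our knowledge, Theorem~\ref{thm: main} is new even for $\mathrm{SL}_3(\Z)$ and for $\F_2\times\Z$. It also settles the question, suggested in \cite[Chapter V]{Bou14} and taken up in \cite{Din24}, of uniqueness of group measure space Cartan subalgebras for weakly amenable $\Gamma$.

Recall that an action is OE-superrigid (resp.\ W$^*$-superrigid) if it is conjugate to every free ergodic p.m.p.\ action with an isomorphic orbit equivalence relation (resp.\ crossed product).

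\begin{cor}\label{cor: applications}
Let $\Gamma\actson X$ and $M$ be as above, and let $\cR$ be the orbit equivalence relation.
\begin{enumerate}
\item For $t>0$ and a free ergodic p.m.p.\ action $\Lambda\actson Y$, one has $M^t\cong L^\infty(Y)\rtimes\Lambda$ if and only if $\cR^t$ is isomorphic to the orbit equivalence relation of $\Lambda\actson Y$.
\item The fundamental groups of $M$ and $\cR$ coincide. They are trivial if $0<\beta_n^{(2)}(\Gamma)<\infty$ for some $n$.
\item The action $\Gamma\actson X$ is W$^*$-superrigid if and only if it is OE-superrigid. In particular, it is W$^*$-superrigid if $X_0$ is diffuse, $\Gamma$ is i.c.c., and one of the following holds: $\Gamma$ is inner amenable; $L\Gamma$ is $L^2$-rigid; $\Gamma$ is exact and not properly proximal.
\end{enumerate}
\end{cor}

Part (3) is an analogue for actions of \cite[Theorem 1.1]{Din24}, without weak amenability. That theorem concerns isomorphisms $M\cong L\Lambda$, where no second Cartan subalgebra is given, and we do not study such isomorphisms here.

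We now describe the proof. Regard an element of $M$ as a random operator on $\ell^2\Gamma$, acting on a quantum particle in an environment $\omega\in X$. Given a regular abelian subalgebra $B$, we repeatedly measure a partition of unity in $B$ and apply a random unitary normalizing $B$. This produces a string of outcomes. The central quantity is the probability $Q$ that two particles in the same environment produce the same string. For $B=L^\infty(X)$ it equals $1$. Suppose instead that $B\not\prec_M L^\infty(X)$.

In Section~\ref{sec: gap} we approximate the measurements by local ones for which two associated operators have small norm. One operator controls the spreading of the particle, and the other controls coincidences in \emph{independent} environments. In Section~\ref{sec: decay} we run a local measurement of the first kind and then a much more accurate one of the second kind, and show that $Q$ decays at a large exponential rate. In Section~\ref{sec: rigidity} we show that such decay makes $B$ rigid for the Bernoulli deformation. This is impossible by Lemma~\ref{lem: nonrigid}.

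Several ingredients come from earlier work. The framework is Popa's deformation/rigidity theory \cite{Pop06b, Pop08}. Section~\ref{sec: gap} follows the pattern of the spectral gap arguments in \cite{OP10, CI10}. It uses normal parts of biduals as in \cite{BC15, DKEP23}, and a map $\Theta$ modelled on Ozawa's treatment of wreath products \cite{Oza06}. Lemma~\ref{lem: hybrid} adapts the hybrid argument for quantum query algorithms \cite{BBBV97}. The polynomial in Section~\ref{sec: rigidity} is the one used for majority amplification, as in \cite{MW05}. Playing regularity against a coarse bimodule is in the spirit of \cite{Hay18}.

\section{Preliminaries}

Throughout, $\Gamma$ and $X_0$ are as in Theorem~\ref{thm: main}, $A=L^\infty(X)$ and $M=A\rtimes\Gamma$. The Bernoulli action is free and ergodic, so $M$ is a II$_1$ factor. We write $\tau$ for the canonical traces, $\cU(B)$ for the unitary group of $B$, and $\cN(B)$ for its normalizer in $\cU(M)$.

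\subsection{Random operators}

For a standard probability space $Z$, put $A_Z=L^\infty(Z^\Gamma)$ and $M_Z=A_Z\rtimes\Gamma$, where $(g\omega)_h=\omega_{g^{-1}h}$. Denote the action on $A_Z$ by $\sigma$, and integration over $Z^\Gamma$ by $\E$. We identify $x\in M_Z$ with a field $(x_\omega)_{\omega\in Z^\Gamma}$ of operators on $\ell^2\Gamma$ by
$$f_\omega\delta_h=f(h^{-1}\omega)\delta_h\quad(f\in A_Z),\qquad (u_g)_\omega\delta_h=\delta_{hg^{-1}}.$$
Then $x_{g\omega}=\lambda_gx_\omega\lambda_g^*$, where $\lambda$ is the left regular representation, and $E_{A_Z}(x)(\omega)=\langle x_\omega\delta_e,\delta_e\rangle$.

We call $x$ \emph{local} if it is a finite sum $\sum f_gu_g$ in which each $f_g$ depends on finitely many coordinates. In that case there is a finite set $F=F^{-1}\ni e$, called a \emph{range} of $x$, such that $x_\omega\delta_h$ and $x_\omega^*\delta_h$ are supported in $hF$ and depend only on $\omega|_{hF}$. If $\omega$ and $\omega'$ agree outside $\{g\}$, then
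\begin{equation}\label{eq: local}
x_\omega-x_{\omega'}=1_{gF}(x_\omega-x_{\omega'})1_{gF}.
\end{equation}
A local element is \emph{finitary} if, for some finite partition $\cP$ of $Z$, it depends on each $\omega_g$ only through the atom $\cP(\omega_g)$ containing it. The finitary elements form a weakly dense $*$-subalgebra of $M_Z$. Its norm closure $\fM_Z$ is generated by the $u_g$ and the copy of $L^\infty(Z)$ at the site $e$.

Let $M_Z^{(2)}$ be the von Neumann algebra of bounded fields of operators on $\ell^2\Gamma\otimes\ell^2\Gamma$ which are covariant for $\lambda\otimes\lambda$. It is isomorphic to $M_Z\ovt\B(\ell^2\Gamma)$, and has a semifinite trace with
$$\|T\|_2^2=\E\sum_{h\in\Gamma}\|T_\omega(\delta_e\otimes\delta_h)\|^2.$$
For $x,y\in M_Z$ we write $x\otimes y\in M_Z^{(2)}$ for the field $x_\omega\otimes y_\omega$. The projection $P_\Delta\in M_Z^{(2)}$ onto the closed span of the vectors $\delta_h\otimes\delta_h$ satisfies $\|P_\Delta\|_2=1$.

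\subsection{Popa's intertwining-by-bimodules}

\begin{thm}[{\cite[Section 2]{Pop06b}, \cite[Theorem A.1]{Pop06a}}]\label{thm: popa}
A von Neumann subalgebra $B\subset M$ satisfies $B\not\prec_MA$ if and only if there are $b_n\in\cU(B)$ with $\|E_A(xb_ny)\|_2\to0$ for all $x,y\in M$. If $B$ is a Cartan subalgebra and $B\prec_MA$, then $B$ and $A$ are unitarily conjugate.
\end{thm}

\subsection{The resampling deformation}

Put $W=X_0\times[0,1]$, $\tilde A=A_{X_0\times W}$ and $\tilde M=M_{X_0\times W}\supset M$. For $t\in[0,1]$ and $(\omega,\zeta)\in X_0^\Gamma\times W^\Gamma$ with $\zeta_g=(\omega'_g,s_g)$, set $\omega^t_g=\omega'_g$ if $s_g<t$, and $\omega^t_g=\omega_g$ otherwise. The formula $\alpha_t(x)_{(\omega,\zeta)}=x_{\omega^t}$ defines trace preserving embeddings $\alpha_t:M\to\tilde M$, and $\|\alpha_t(x)-x\|_2\to0$ as $t\to0$.

The map $\Phi_t=E_M\circ\alpha_t$ acts on each Fourier coefficient by applying $f\mapsto(1-t)f+t\int f$ at every site. It is thus a positive contraction of $L^2M$.

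Write $\fM=\fM_{X_0}$ and $\tilde\fM=\fM_{X_0\times W}$. The maps $\alpha_t$ and $\alpha_t^{-1}\circ E_{\alpha_t(M)}$ act site by site, so the first sends $\fM$ into $\tilde\fM$ and the second sends $\tilde\fM$ into $\fM$.

The next two lemmas are versions of well-known facts from \cite{Pop06b, Ioa07}. We include proofs for this deformation.

\begin{lem}\label{lem: mixing}
Let $B\subset M$ satisfy $B\not\prec_MA$, and let $c\in\tilde M$. Suppose that for every $b\in\cU(B)$ there is $b'\in\cU(M)$ with $bc=cb'$. Then $c\in M$. In particular, $B'\cap\tilde M\subset M$.
\end{lem}

\begin{proof}
Take $b_n$ as in Theorem~\ref{thm: popa}. Let $\phi,\phi'\in\tilde A$ depend on finitely many coordinates and satisfy $E_A(\phi)=E_A(\phi')=0$. Then
$$E_M(\phi'b_n\phi)=\sum_gE_A(\phi'\sigma_g(\phi))\,E_A(b_nu_g^*)u_g,$$
and $E_A(\phi'\sigma_g(\phi))=0$ for all but finitely many $g$. So the sum tends to $0$ in $\|\cdot\|_2$. By density, $\|E_M(c_0^*b_nc_0)\|_2\to0$ whenever $E_M(c_0)=0$. For $c_0=c-E_M(c)$ we have $b_nc_0=c_0b_n'$, so this norm equals $\|E_M(c_0^*c_0)\|_2$. Hence $c_0=0$.
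\end{proof}

\begin{lem}\label{lem: nonrigid}
If $B\subset M$ is regular and $B\not\prec_MA$, then $\inf_{b\in\cU(B)}\|\Phi_t(b)\|_2=0$ for every $t\in(0,1]$.
\end{lem}

\begin{proof}
Suppose the infimum is $\delta>0$. Then $\tau(b^*\alpha_t(b))\geq\|\Phi_t(b)\|_2^2\geq\delta^2$ for all $b\in\cU(B)$. The element $v$ of minimal $\|\cdot\|_2$ in the closed convex hull of the $b^*\alpha_t(b)$ is therefore nonzero, and $bv=v\alpha_t(b)$ for $b\in B$. If $u\in\cN(B)$, then $c=v\alpha_t(u)v^*$ satisfies $bc=c\,u^*bu$ for $b\in B$. Lemma~\ref{lem: mixing} and regularity give $v\alpha_t(M)v^*\subset M$.

Let $h\in A$ be a nonconstant $\{\pm1\}$-valued function of $\omega_e$, so that $\kappa=\|\Phi_t(h)\|_2<1$. For finite $D\subset\Gamma$ put $h_D=\prod_{g\in D}\sigma_g(h)$. For finite $K\subset\Gamma$ the unitaries $\alpha_t(h_D)$, $D\subset K$, form a group. If $E_K$ is the conditional expectation onto its commutant in $\tilde M$, then
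\begin{equation}\label{eq: average}
2^{-|K|}\sum_{D\subset K}\|v\alpha_t(h_D)v^*\|_2^2=\|E_K(v^*v)\|_2^2\geq\tau(v^*v)^2.
\end{equation}
On the other hand, if $\phi,\phi'\in\tilde A$ depend only on the coordinates in a finite set $F$, then
$$\|E_M(u_g\phi\,\alpha_t(h_D)\phi'u_{g'})\|_2\leq\|\phi\phi'\|\,\kappa^{|D\setminus F|}.$$
Approximate $v$ and $v^*$ in $\|\cdot\|_2$ by local contractions. We find that the average of $\|E_M(v\alpha_t(h_D)v^*)\|_2^2$ over $D\subset K$ tends to $0$ as $|K|\to\infty$. Since $v\alpha_t(h_D)v^*\in M$, this contradicts \eqref{eq: average}.
\end{proof}

\subsection{Two inequalities on product spaces}

Let $f$ be a bounded real function of finitely many independent random variables $\omega=(\omega_g)$. Let $\omega^{(g)}$ be obtained by replacing $\omega_g$ with an independent copy. The Efron--Stein inequality \cite[Theorem 3.1]{BLM13} states that
\begin{equation}\label{eq: ES}
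\Var(f)\leq\frac12\sum_g\E\big(f(\omega)-f(\omega^{(g)})\big)^2.
\end{equation}

Next, let $\cP$ be a finite partition of $X_0$ into sets of measure at least $m_0>0$. By the hypercontractivity theorem for finite product spaces \cite[Chapter 10]{ODo14}, $\|\Phi_r(f)\|_2\leq\|f\|_{q/(q-1)}$ for every function $f$ of $(\cP(\omega_g))_g$, provided that $q>2$ and $1-r\leq(q-1)^{-1/2}m_0^{1/2-1/q}$. Given $r\in(0,1)$, this condition holds for $q$ close to $2$. Hence there is $\theta=\theta(\cP,r)\in(0,1)$ such that
\begin{equation}\label{eq: hyper}
\|\Phi_r(f)\|_2^2\leq(\E f)^{1+\theta}\quad\text{for all such $f$ with }0\leq f\leq1.
\end{equation}

\subsection{Instruments and models}

An \emph{instrument} in $M_Z$ is a family $\ba=(a_{s,i})$ of elements of $M_Z$, indexed by a \emph{seed} $s$ in a finite probability space $(S,m)$ and an \emph{outcome} $i$ in a finite set, such that
$$\sum_ia_{s,i}^*a_{s,i}\leq1\quad\text{and}\quad\sum_ia_{s,i}a_{s,i}^*\leq1\qquad\text{for every }s.$$
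It is local, or finitary, if all its elements are. We abbreviate
$$\sum_{a\in\ba}f(a)=\sum_sm(s)\sum_if(a_{s,i}).$$
The adjoint $\ba^*=(a_{s,i}^*)$ and the product $\ba\ba'=(a_{s,i}a'_{s',i'})$, with independent seeds, are instruments. So are convex combinations, formed by taking the disjoint union of the seed spaces and padding with zeros. For instruments with the same index sets, $\sum_{(a,b)}$ denotes the weighted sum over the common indices, and
$$d(\ba,\bb)^2=\sum_{(a,b)}\|a-b\|_2^2.$$

Let $B\subset M$ be abelian. A \emph{$B$-instrument} is one of the form $b_{s,i}=v_sp_{s,i}$, where $v_s\in\cN(B)$ and, for each $s$, the $p_{s,i}$ are projections in $B$ with sum $1$. These are closed under adjoints, products and convex combinations. An \emph{$\eps$-model} of $B$ is a finitary instrument $\ba$ in $M$ with $d(\ba,\bb)\leq\eps$ for some $B$-instrument $\bb$. Convex combinations of $\eps$-models are $\eps$-models.

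For an instrument $\ba$ in $M_Z$, the formula
$$\xi\mapsto\sum_{a\in\ba}(a\otimes a)\,\xi\,(a\otimes a)^*$$
defines an operator $\cT^{(1)}_\ba$ on $L^2(M_Z\ovt M_Z)$ and an operator $\cT_\ba^{(2)}$ on $L^2(M_Z^{(2)})$. Both are contractions by Cauchy--Schwarz, and $\ba\mapsto\cT_\ba^{(j)}$ preserves products, adjoints and convex combinations. Directly from the definitions,
\begin{equation}\label{eq: moments}
\begin{aligned}
\langle\cT^{(1)}_\ba1,1\rangle&=\sum_{a\in\ba}\tau(a^*a)^2,\\
\langle\cT_\ba^{(2)}P_\Delta,P_\Delta\rangle&=\sum_{a\in\ba}\E\,\|a_\omega\delta_e\|_{\ell^4}^4.
\end{aligned}
\end{equation}
Finally, the \emph{collision probability} of $\ba$ is
$$Q(\ba)=\sum_{a\in\ba}\|E_{A_Z}(a^*a)\|_2^2=\sum_{a\in\ba}\E\,\|a_\omega\delta_e\|^4.$$

\section{Spectral gap for two particles}\label{sec: gap}

The purpose of this section is to construct models for which the operators $\cT^{(j)}$ are small. This is where nonamenability of $\Gamma$ enters.

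\begin{prop}\label{prop: gap}
Let $B\subset M$ be a regular abelian subalgebra with $B\not\prec_MA$. For every $j\in\{1,2\}$ and $\eps>0$ there is an $\eps$-model $\ba$ of $B$ with $\|\cT_\ba^{(j)}\|\leq\eps$.
\end{prop}

We fix $j$ and set up notation for the proof. Define $\cL\subset\tilde\cL$ by
$$\cL=L^2(M\ovt M),\quad\tilde\cL=L^2(\tilde M\ovt M)\quad\text{if }j=1,$$
$$\cL=L^2(M^{(2)}),\quad\tilde\cL=L^2(\tilde M^{(2)})\quad\text{if }j=2.$$
Let $V_t:\cL\to\tilde\cL$ be the isometry induced by $\alpha_t\otimes\id$ if $j=1$, and by the substitution $\omega\mapsto\omega^t$ if $j=2$. Extend it by $0$ on $\tilde\cL\ominus\cL$. Then $V_0$ is the projection onto $\cL$, and $V_0V_t$ is a positive contraction, as $\Phi_t$ is.

On $\tilde\cL$, let $\pi_1(x),\pi_2(x)$ be left multiplication by $x\otimes1$ and $1\otimes x$, and let $\pi_3(x),\pi_4(x)$ be the corresponding right multiplications. These four actions of $M$ commute with each other and with $V_0$. Put
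$$\Pi(x)=\pi_1(x)\pi_2(x)\pi_3(x^*)\pi_4(x^*),$$
so that $\cT^{(j)}_\ba=\sum_{a\in\ba}\Pi(a)V_0$. Call an index $k$ \emph{deformed} if $j=2$ or $k\in\{1,3\}$. For deformed $k$, the action $\pi_k$ is defined on $\tilde M$, still commutes with the other three, and satisfies
\begin{equation}\label{eq: Vt}
\begin{aligned}
V_t\pi_k(x)&=\pi_k(\alpha_t(x))V_t&&(x\in M),\\
V_t^*\pi_k(y)V_t&=\pi_k\big(\alpha_t^{-1}E_{\alpha_t(M)}(y)\big)V_0&&(y\in\tilde M).
\end{aligned}
\end{equation}
For the remaining indices, $\pi_k(M)$ commutes with $V_t$.

\begin{lem}\label{lem: Theta}
There is a positive linear map $\Theta:\ell^\infty\Gamma\to\B(\tilde\cL)$ with $\Theta(1)=1-V_0$, whose range commutes with $\pi_k(M)$ for $k=2,3,4$, and such that $\pi_1(u_g)\Theta(f)\pi_1(u_g)^*=\Theta(f(g^{-1}\,\cdot\,))$.
\end{lem}

\begin{proof}
Describe vectors of $\tilde\cL$ by their matrix entries. If $j=2$, these are functions $T(\omega,\zeta;h_1,h_2,h_3,h_4)$. If $j=1$, they are $L^2M$-valued functions $T(\omega,\zeta;h_1,h_3)$. In both cases $h_1$ is the row index of the first tensor factor, $T$ is invariant under the diagonal action of $\Gamma$, and $\|T\|$ is the $L^2$-norm of the restriction to $h_1=e$.

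For finite $D\subset\Gamma$, let $P_D$ be the projection of $L^2(W^\Gamma)$ onto $\bigotimes_{h\in D}(L^2W\ominus\C)$, acting in the variable $\zeta$. These projections are orthogonal and have sum $1$, and $P_\emptyset$ induces $V_0$. Set
$$(\Theta(f)T)(\,\cdot\,;h_1,\dots)=\sum_{D\neq\emptyset}\Big(\frac1{|D|}\sum_{h\in D}f(h_1^{-1}h)\Big)P_DT(\,\cdot\,;h_1,\dots).$$
This preserves diagonal invariance, is positive in $f$, and gives $\Theta(1)=1-V_0$. The actions $\pi_2,\pi_3,\pi_4$ of $M$ do not move $h_1$, and their coefficients do not depend on $\zeta$. So they commute with $\Theta(f)$. The last formula holds because $(\pi_1(u_g)T)(\,\cdot\,;h_1,\dots)=T(\,\cdot\,;h_1g,\dots)$.
\end{proof}

Now let $\B(\tilde\cL)\subset\B(\tilde\cL)^{**}\subset\B(\cH)$ be the universal representation. From here on we use the $\pi_k$ only on the ${\rm C}^*$-algebras $\fM$ and $\tilde\fM$. Let $z\in\fM^{**}$ be the central support of $\tau$, and identify $z\fM^{**}$ with $M$. Each $\pi_k|_\fM$ extends to a normal map $\pi_k^{**}:\fM^{**}\to\B(\tilde\cL)^{**}$, and these maps have commuting ranges. Put $q=\prod_k\pi_k^{**}(z)$.

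A vector $\eta\in\cH$ lies in $q\cH$ exactly when its four \emph{marginals} $x\mapsto\langle\pi_k(x)\eta,\eta\rangle$ on $\fM$ extend to normal functionals on $M$. On $q\cH$ the maps $\pi_k^{**}$ give four commuting normal actions $\bar\pi_k$ of $M$. They agree there with $\pi_k$ on $\fM$, and they commute with $V_0$. Define $\bar\Pi$ from the $\bar\pi_k$ by the formula used for $\Pi$.

\begin{lem}\label{lem: fixed vector}
Suppose that, for some $\eps>0$, every $\eps$-model $\ba$ of $B$ has $\|\cT_\ba^{(j)}\|>\eps$. Then there is a unit vector $\xi\in qV_0\cH$ whose marginals all equal $\tau$, and such that
\begin{equation}\label{eq: fixed}
\bar\Pi(v)\xi=\xi\quad(v\in\cN(B)),\qquad\bar\pi_k(b)\xi=\bar\pi_1(b)\xi\quad(b\in B,\ 1\leq k\leq4).
\end{equation}
\end{lem}

\begin{proof}
Let $\cC\subset\B(\tilde\cL)$ be the convex set of operators $\cT^{(j)}_\ba$ with $\ba$ an $\eps$-model. By assumption and Hahn--Banach, $0$ is not in the weak$^*$ closure $\bar\cC$ of $\cC$ in $\B(\tilde\cL)^{**}$.

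Let $\bb=(v_sp_{s,i})$ be a $B$-instrument, viewed in $z\fM^{**}$. We approximate it in the $*$-strong topology of $\fM^{**}$. By Kaplansky's theorem, $v_s$ is a limit of finitary contractions $x_s$, and the column $(p_{s,i})_i$ is a limit of contractive columns over $\fM$. Taking absolute values of the entries and making a small norm perturbation, we obtain finitary self-adjoint $y_{s,i}\to p_{s,i}$ with $\sum_iy_{s,i}^2\leq1$. The families $(x_sy_{s,i})$ are instruments, and they are eventually $\eps$-models. Therefore
$$\bar\cT_\bb:=\sum_{b\in\bb}\bar\Pi(b)\,qV_0\in\bar\cC.$$

The operators $\bar\cT_\bb$ form a convex semigroup of contractions of $qV_0\cH$. Given $\xi_1,\dots,\xi_n\in qV_0\cH$, the element of minimal norm in the closure of $\{(\bar\cT_\bb\xi_1,\dots,\bar\cT_\bb\xi_n)\}_\bb$ is fixed by this semigroup. If it were always zero, we would have $0\in\bar\cC$. So the semigroup fixes a unit vector $\xi$.

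Taking $\bb=(v)$ gives $\bar\Pi(v)\xi=\xi$. Taking $\bb=(p,1-p)$ for a projection $p\in B$ gives $\xi=\bar\Pi(p)\xi+\bar\Pi(1-p)\xi$, so that $\bar\pi_k(p)\xi=\bar\Pi(p)\xi$ for every $k$. This proves \eqref{eq: fixed}. Each marginal of $\xi$ is a normal state on $M$ invariant under conjugation by $\cN(B)$. As $\cN(B)$ generates the factor $M$, it equals $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: gap}]
Suppose the proposition fails. Take $\xi$ from Lemma~\ref{lem: fixed vector} and put $\xi_t=V_t\xi$, so that $\xi_0=\xi$. By \eqref{eq: Vt}, the marginals of $\xi_t$ equal $\tau$ on $\fM$, and for deformed $k$ they equal $\tau$ on $\tilde\fM$. In particular $\xi_t\in q\cH$.

We first show that
\begin{equation}\label{eq: stable}
\lim_{t\to0}\|\xi_t-\xi\|=0.
\end{equation}
Let $v\in\cN(B)$ and let $x\in\fM$ be a contraction. Changing one of the four commuting factors at a time, we get
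\begin{align*}
\|\bar\Pi(v)\xi_t-\xi_t\|&\leq\|\bar\Pi(v)\xi_t-\Pi(x)\xi_t\|+\|\Pi(x)\xi_t-V_t\Pi(x)\xi\|+\|\Pi(x)\xi-\xi\|\\
&\leq8\|x-v\|_2+4\|x-\alpha_t(x)\|_2.
\end{align*}
Hence the left side tends to $0$ as $t\to0$. The same is then true with $\eta_t=(1-V_0)\xi_t$ in place of $\xi_t$. The marginals of $\eta_t$ are dominated by $\tau$.

Let $\cD\subset\B(q\cH)$ be the commutant of $\bar\pi_2(M)\cup\bar\pi_3(M)\cup\bar\pi_4(M)$. It contains $\bar\pi_1(M)$ and $q\Theta(\ell^\infty\Gamma)q$. Let $\psi$ be any weak$^*$ limit point, as $t\to0$, of the functionals $Y\mapsto\langle Y\eta_t,\eta_t\rangle$ on $\cD$. For $Y\in\cD$ and $v\in\cN(B)$ we have $\bar\pi_1(v)^*Y\bar\pi_1(v)=\bar\Pi(v)^*Y\bar\Pi(v)$. So
$$\psi(\bar\pi_1(x)Y)=\psi(Y\bar\pi_1(x))$$
for all $x$ in the span of $\cN(B)$. Since $\psi\circ\bar\pi_1\leq\tau$, both sides are $\|\cdot\|_2$-continuous in $x$, and the identity holds for all $x\in M$. By Lemma~\ref{lem: Theta}, $f\mapsto\psi(q\Theta(f)q)$ is a left invariant positive functional on $\ell^\infty\Gamma$ of mass $\psi(1)$. As $\Gamma$ is nonamenable, $\psi(1)=0$. Thus $\|\eta_t\|\to0$. Finally, since $0\leq V_0V_t\leq1$,
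$$\|\xi_t-\xi\|^2=2-2\langle V_0V_t\xi,\xi\rangle\leq2-2\|V_0V_t\xi\|^2=2\|\eta_t\|^2.$$
This proves \eqref{eq: stable}.

Now let $b,b'\in\cU(B)$ and $\delta>0$. Choose contractions $x,x'\in\fM$ within $\delta$ of $b,b'$ in $\|\cdot\|_2$, and put $y=\alpha_t(x')$. By \eqref{eq: fixed} and \eqref{eq: Vt},
$$\|(\pi_1(x)-\pi_2(x))\xi\|\leq2\delta,\qquad\|(\pi_1(y)-\pi_3(y))\xi\|\leq2\delta+2\|\xi_t-\xi\|.$$
The actions $\pi_1,\pi_2,\pi_3$ commute. Therefore $\pi_1(xy)\xi$ and $\pi_1(yx)\xi$ are both within $4\delta+2\|\xi_t-\xi\|$ of the vector $\pi_2(x)\pi_3(y)\xi$. The first marginal of $\xi$ on $\tilde\fM$ is $\tau$, so letting $\delta\to0$ gives
$$\|b\alpha_t(b')-\alpha_t(b')b\|_2\leq4\|\xi_t-\xi\|\qquad\text{for all }b,b'\in\cU(B).$$
Averaging over $b$, we see that $\alpha_t(b')$ is within $4\|\xi_t-\xi\|$ of $B'\cap\tilde M$. This algebra lies in $M$ by Lemma~\ref{lem: mixing}. By \eqref{eq: stable}, for small $t>0$ we get $\|\Phi_t(b')\|_2\geq1/2$ for all $b'\in\cU(B)$. This contradicts Lemma~\ref{lem: nonrigid}.
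\end{proof}

\section{Decay of the collision probability}\label{sec: decay}

Here we bound $Q$ for a measurement with two phases. The first phase spreads the particle over many sites, so that no single site has much influence on the second. It also reads a slightly resampled environment, which leaves enough independent randomness for the second phase. The subalgebra $B$ does not appear in this section.

\begin{prop}\label{prop: decay}
Let $\ba_1$ be a finitary instrument in $M$ and $r\in(0,1)$. There are constants $L,\theta>0$ with the following property. For every local instrument $\ba_2$ in $M$ there is $C>0$ such that, whenever $1\leq n\leq k,l\leq2n$,
$$Q\big((\ba_2^*\ba_2)^l\,\alpha_r(\ba_1^*\ba_1)^k\big)\leq Cn^4\,\|\cT^{(2)}_{\ba_1}\|^n+L^n\,\|\cT^{(1)}_{\ba_2}\|^{\theta n}.$$
Here $Q$ is computed in $\tilde M$.
\end{prop}

It is essential that $L$ and $\theta$ do not depend on $\ba_2$. We begin with a deterministic estimate.

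\begin{lem}\label{lem: hybrid}
For $1\leq p\leq m$, let $(y^p_i)_i$ be a finite family of local elements of $M$ with range $F$ and $\sum_i(y^p_i)^*y^p_i\leq1$. For a word $u=(i_1,\dots,i_p)$ write $y^u=y^p_{i_p}\cdots y^1_{i_1}$. Let $\psi\in\ell^2\Gamma$ and $\omega\in X$, and for each $g$ let $\omega^{(g)}$ agree with $\omega$ outside $\{g\}$. Then
$$\sum_{g\in\Gamma}\sum_{|u|=m}\Big(\|y^u_\omega\psi\|^2-\|y^u_{\omega^{(g)}}\psi\|^2\Big)^2\leq Cm^3\sum_{|u|<m}\|y^u_\omega\psi\|_{\ell^\infty}^2\|y^u_\omega\psi\|^2,$$
where $C$ depends only on $|F|$.
\end{lem}

\begin{proof}
Replace $\omega$ by $\omega^{(g)}$ in one factor of $y^u$ at a time, starting from the left. This writes the difference as $\sum_{p=1}^m\Delta_p(g,u)$. Fix $p$ and write $u=(u',i,u'')$ with $|u'|=p-1$. Put $\chi=y^{u'}_\omega\psi$ and $y=y^p_i$. Let $O^{u''}=x^*x$, where $x$ is the product of the factors indexed by $u''$. Then
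$$\Delta_p(g,u)=\operatorname{Re}\big\langle O^{u''}_{\omega^{(g)}}(y_\omega+y_{\omega^{(g)}})\chi,\ (y_\omega-y_{\omega^{(g)}})\chi\big\rangle.$$
By \eqref{eq: local}, the second vector is supported in $gF$ and has norm at most $2|F|^{1/2}\|\chi\|_{\ell^\infty}$. Hence, for fixed $u'$,
\begin{equation}\label{eq: one step}
\sum_g\sum_{i,u''}\Delta_p(g,u)^2\leq4|F|\,\|\chi\|_{\ell^\infty}^2\sum_g\|1_{gF}(U_g+U_g')\chi\|^2,
\end{equation}
where $U_g,U'_g:\ell^2\Gamma\to\bigoplus_{i,u''}\ell^2\Gamma$ are the columns
$$U_g=\big(O^{u''}_{\omega^{(g)}}(y_i^p)_\omega\big)_{i,u''},\qquad U'_g=\big(O^{u''}_{\omega^{(g)}}(y_i^p)_{\omega^{(g)}}\big)_{i,u''}.$$

Let $U$ be the same column with everything evaluated at $\omega$. It is a product of at most $2m$ contractions between direct sums of copies of $\ell^2\Gamma$. Indeed, one first applies the columns $(y^{p}_i)_i,\dots,(y^m_i)_i$ in each summand, and then block diagonal operators whose blocks are the adjoint factors. The operator $U_g$ is obtained by evaluating some of these contractions at $\omega^{(g)}$. Telescoping and \eqref{eq: local} give
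$$\|(U_g-U)\chi\|\leq2\sum_{s}\|1_{gF}\chi_s\|.$$
Here the $\chi_s$ are the at most $2m$ intermediate vectors in the computation of $U\chi$. They do not depend on $g$, and $\|\chi_s\|\leq\|\chi\|$. Since $\sum_g1_{gF}=|F|$, we obtain
$$\sum_g\|1_{gF}U_g\chi\|^2\leq2|F|\|\chi\|^2+32m^2|F|\|\chi\|^2,$$
and the same holds for $U'_g$. So \eqref{eq: one step} is at most $Cm^2\|\chi\|^2_{\ell^\infty}\|\chi\|^2$. Sum over $u'$ and $p$, and use $(\sum_p\Delta_p)^2\leq m\sum_p\Delta_p^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: decay}]
Choose a finite partition $\cP$ of $X_0$ and a range $F$ which work for all elements of $\ba_1$, and let $\theta=\theta(\cP,r)$ be as in \eqref{eq: hyper}. Let $\cF$ be the $\sigma$-algebra generated by the variables $\cP(\omega^r_g)$, $g\in\Gamma$. Conditionally on $\cF$, the variables $\omega_g$ are independent.

Put $\bx=\alpha_r(\ba_1^*\ba_1)^k$ and $\by=(\ba_2^*\ba_2)^l$. For $x\in\bx$, the vector $\psi_x=x_{(\omega,\zeta)}\delta_e$ is $\cF$-measurable and supported in $K=F^{4n}$. With $f_{x,y}=\|y_\omega\psi_x\|^2$, we have
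\begin{equation}\label{eq: split}
Q(\by\bx)=\sum_{x\in\bx}\sum_{y\in\by}\E\Var(f_{x,y}\mid\cF)+\sum_{x\in\bx}\sum_{y\in\by}\E\big(\E[f_{x,y}\mid\cF]^2\big).
\end{equation}

The instrument $\by$ is a product of $m=2l\leq4n$ factors. Let $\by_p$ be the product of the $p$ rightmost ones. Apply \eqref{eq: ES} conditionally on $\cF$, and then Lemma~\ref{lem: hybrid} for each choice of seeds. The first sum in \eqref{eq: split} is then at most
$$Cm^3\sum_{p<m}\ \sum_{c\in\by_p\bx}\E\big(\|c\delta_e\|^2_{\ell^\infty}\|c\delta_e\|^2\big)\leq Cm^3\sum_{p<m}\Big(\sum_{c\in\by_p\bx}\E\|c\delta_e\|_{\ell^4}^4\Big)^{1/2},$$
where $C$ depends on $\ba_2$. We have used Cauchy--Schwarz and $Q(\by_p\bx)\leq1$. The substitution $\omega\mapsto\omega^r$ is a trace preserving embedding $M^{(2)}\to\tilde M^{(2)}$ which fixes $P_\Delta$. So by \eqref{eq: moments},
$$\sum_{c\in\by_p\bx}\E\|c\delta_e\|_{\ell^4}^4=\langle\cT^{(2)}_{\by_p}\cT^{(2)}_\bx P_\Delta,P_\Delta\rangle\leq\|\cT^{(2)}_\bx P_\Delta\|_2\leq\|\cT^{(2)}_{\ba_1}\|^{2k}.$$
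Thus the first sum in \eqref{eq: split} is at most $C(4n)^4\|\cT^{(2)}_{\ba_1}\|^n$.

For the second sum, put $\nu_{y,h}(\omega)=\|y_\omega\delta_h\|^2$. This function takes values in $[0,1]$ and has mean $\tau(y^*y)$. Let $\bar\nu_{y,h}$ be its conditional expectation given $(\cP(\omega_g))_g$. Then $\E[\nu_{y,h}\mid\cF]=\Phi_r(\bar\nu_{y,h})(\omega^r)$, so \eqref{eq: hyper} gives
$$\E\big(\E[\nu_{y,h}\mid\cF]^2\big)\leq\tau(y^*y)^{1+\theta}.$$
By Cauchy--Schwarz, $f_{x,y}\leq\|\psi_x\|^2\sum_{h\in K}\nu_{y,h}$. Moreover $\sum_{x\in\bx}\|\psi_x\|^4\leq1$ pointwise. Hence the second sum in \eqref{eq: split} is at most
$$|K|^2\sum_{y\in\by}\tau(y^*y)^{1+\theta}\leq|K|^2\Big(\sum_{y\in\by}\tau(y^*y)^2\Big)^\theta\leq|F|^{8n}\,\|\cT^{(1)}_{\ba_2}\|^{2l\theta}.$$
Here we used H\"older's inequality with $\sum_{y\in\by}\tau(y^*y)\leq1$, and then \eqref{eq: moments}. The proposition follows with $L=|F|^8$.
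\end{proof}

\section{From decay to rigidity}\label{sec: rigidity}

We now show that fast decay of $Q$ prevents $B$ from being moved far by the deformation. Commutativity of $B$ enters through the identity \eqref{eq: commutativity} below.

\begin{prop}\label{prop: rigidity}
Let $B\subset M$ be abelian. For $j=1,2$, let $\ba_j$ be a local instrument in $\tilde M$ and $\bb_j$ a $B$-instrument with $d(\ba_j,\bb_j)<10^{-3}$. Put $\ba_{k,l}=(\ba_2^*\ba_2)^l(\ba_1^*\ba_1)^k$ and suppose that
$$\lim_{n\to\infty}9^{16n}\max_{n\leq k,l\leq2n}Q(\ba_{k,l})=0.$$
Then there is $t>0$ such that $\|\Phi_t(b)\|_2\geq1/2$ for all $b\in\cU(B)$.
\end{prop}

We need a second, independent resampling. Put $\hat M=M_{X_0\times W\times W}$, which contains $\tilde M$ through the first two coordinates. Define $\beta_t:M\to\hat M$ in the same way as $\alpha_t$, using the last copy of $W$. Then $E_{\tilde M}\circ\beta_t=\Phi_t$.

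\begin{lem}\label{lem: fourth moment}
Let $c\in\hat M$ be local with $E_{\tilde M}(c)=0$. There is $C>0$ such that, for all local instruments $\ba,\ba'$ in $\tilde M$,
$$\sum_{a\in\ba}\sum_{a'\in\ba'}\|a\,c\,a'^*\|_4^4\leq C\big(Q(\ba)+Q(\ba')\big).$$
\end{lem}

\begin{proof}
The fourth root of the left side is a seminorm in $c$, and $Q(\ba'u_g^*)=Q(\ba')$. So we may assume that $c$ is a real function of the coordinates in a finite symmetric set $F\ni e$, with $E_{\tilde A}(c)=0$. We may also fix the seeds.

Put $x_i=a_i^*a_i$ and $x'_j=(a_j')^*a'_j$, and write $x_i(h,k)$ and $x'_j(h,k)$ for their matrix entries. Let $c_h$ be the diagonal entries of $c$. Then $\|a_ic(a'_j)^*\|_4^4=\tau(cx_icx'_jcx_icx'_j)$ equals
$$\E\sum_{h_2,h_3,h_4}c_{h_1}c_{h_2}c_{h_3}c_{h_4}\,x_i(h_1,h_2)\,x'_j(h_2,h_3)\,x_i(h_3,h_4)\,x'_j(h_4,h_1),$$
where $h_1=e$. The sum is finite by locality.

Integrate over the last copy of $W^\Gamma$, on which $x_i$ and $x'_j$ do not depend. The integral of $c_{h_1}c_{h_2}c_{h_3}c_{h_4}$ is bounded by $\|c\|^4$. It vanishes if one of the sets $h_mF$ is disjoint from the other three. A graph on four vertices with no isolated vertex contains a perfect matching or a spanning star. So we need only keep tuples for which $\{1,2,3,4\}$ splits into two pairs $\{m,m'\}$ with $h_m^{-1}h_{m'}\in K:=F^4$. We bound the contribution of each of the three splittings.

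Consider either of the two splittings which match $\{1,2\}$ with $\{3,4\}$. Put
$$\rho(h,k)=\sum_i|x_i(h,k)|^2,\qquad\gamma(h)=\sum_jx'_j(h,h)^2.$$
Then $\E\gamma(h)=Q(\ba')$. The kernel $\rho$ is symmetric, and $\sum_k\rho(h,k)\leq1$ because $\sum_ix_i^2\leq1$. Positivity gives $|x'_j(h,k)|^2\leq x'_j(h,h)x'_j(k,k)$. By the inequality of arithmetic and geometric means,
\begin{multline*}
\sum_{i,j}\big|x_i(h_1,h_2)\,x'_j(h_2,h_3)\,x_i(h_3,h_4)\,x'_j(h_4,h_1)\big|\\
\leq\frac18\big(\rho(h_1,h_2)+\rho(h_3,h_4)\big)\sum_{m=1}^4\gamma(h_m).
\end{multline*}
Each of the eight terms on the right, and the set of tuples being summed, is invariant under the diagonal action of $\Gamma$. In a term containing $\gamma(h_m)$ we may therefore impose $h_m=e$ instead of $h_1=e$, without changing the expected sum. Then one of the two arguments of $\rho$ lies in $K$. Summing $\rho$ over its other argument gives at most $1$, and one further index has at most $|K|$ possible values. So each of the eight terms has expected sum at most $|K|^2Q(\ba')$.

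The third splitting matches $\{2,3\}$ with $\{4,1\}$. Exchanging the roles of $x$ and $x'$ bounds it by $|K|^2Q(\ba)$. Thus $C=2|K|^2\|c\|^4$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: rigidity}]
Put $\delta=10^{-3}$, and fix $t>0$ so small that $d(\ba_j,\beta_t(\bb_j))<\delta$ for $j=1,2$. Define operators on $L^2\hat M$ by
$$T_jx=\sum_{(a,b)\in(\ba_j,\bb_j)}\beta_t(b)^*\,x\,a,\qquad R_j=T_jT_j^*.$$
By Cauchy--Schwarz, $T_j$ is a contraction and $|\langle T_j1,1\rangle|\geq1-\delta$. Hence $0\leq R_j\leq1$ and $\langle R_j1,1\rangle\geq1-2\delta$. With the $B$-instrument $\bb_{k,l}=(\bb_2^*\bb_2)^l(\bb_1^*\bb_1)^k$, we have
$$w_{k,l}:=R_1^kR_2^l1=\sum_{(a,b)\in(\ba_{k,l},\bb_{k,l})}\beta_t(b)^*a\ \in\hat M.$$

Consider the polynomial
$$\varphi_n(s)=\sum_{k=n}^{2n}\binom{2n}ks^k(1-s)^{2n-k}=\sum_{k=n}^{2n}\gamma_{n,k}s^k.$$
Its coefficients satisfy $\sum_k|\gamma_{n,k}|\leq\sum_k\binom{2n}k2^{2n-k}\leq9^n$. For $s\in[0,1]$ we have $0\leq\varphi_n(s)\leq1$, and Markov's inequality for the binomial distribution gives $1-\varphi_n(s)\leq2(1-s)$. Therefore
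$$\|1-\varphi_n(R_j)1\|_2^2\leq2\langle(1-R_j)1,1\rangle\leq4\delta.$$
So the element
$$w_n=\varphi_n(R_1)\varphi_n(R_2)1=\sum_{n\leq k,l\leq2n}\gamma_{n,k}\gamma_{n,l}\,w_{k,l}$$
satisfies
\begin{equation}\label{eq: wn}
\|w_n\|_2\leq1,\qquad\|w_n-1\|_2\leq4\sqrt\delta.
\end{equation}

Fix $b_0\in\cU(B)$ and a local $c\in\hat M$ with $E_{\tilde M}(c)=0$. We have
$$\tau\big(w_{k',l'}^*\beta_t(b_0)w_{k,l}\,c\big)=\sum_{(a,b)}\sum_{(a',b')}\tau\big(\beta_t(b'b_0b^*)\,a\,c\,a'^*\big),$$
where the sums run over $(\ba_{k,l},\bb_{k,l})$ and $(\ba_{k',l'},\bb_{k',l'})$. Write $b=vp$ and $b'=v'p'$ with $v,v'\in\cN(B)$ and projections $p,p'\in B$. Since $B$ is abelian, $b'b_0b^*=v'b_0\,p'p\,v^*$ is a partial isometry whose support has trace $\tau(p'p)$. Thus
\begin{equation}\label{eq: commutativity}
\sum_b\sum_{b'}\|\beta_t(b'b_0b^*)\|_{4/3}^{4/3}=1.
\end{equation}
H\"older's inequality and Lemma~\ref{lem: fourth moment} now give
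$$\big|\tau\big(w_{k',l'}^*\beta_t(b_0)w_{k,l}\,c\big)\big|\leq C^{1/4}\big(Q(\ba_{k,l})+Q(\ba_{k',l'})\big)^{1/4}.$$
Consequently,
$$\big|\tau(w_n^*\beta_t(b_0)w_nc)\big|\leq9^{4n}\Big(2C\max_{n\leq k,l\leq2n}Q(\ba_{k,l})\Big)^{1/4}\longrightarrow0.$$
By \eqref{eq: wn}, $\|w_n^*\beta_t(b_0)w_n-\beta_t(b_0)\|_1\leq8\sqrt\delta$ for every $n$. Hence
$$|\tau(\beta_t(b_0)c)|\leq8\sqrt\delta\,\|c\|.$$
This bound no longer involves the constant $C$. Apply it to $c=y-E_{\tilde M}(y)$, where $y$ runs through local contractions converging to $\beta_t(b_0)^*$ in $\|\cdot\|_2$. We obtain $1-\|\Phi_t(b_0)\|_2^2\leq16\sqrt\delta<3/4$, as required.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem~\ref{thm: regular}]
Suppose that $B\subset M$ is regular and abelian and that $B\not\prec_MA$. Put $\eps=9^{-17}$. We make three choices, in this order.

First, by Proposition~\ref{prop: gap}, choose an $\eps$-model $\ba_1$ of $B$ with $\|\cT^{(2)}_{\ba_1}\|\leq\eps$. Let $\bb_1$ be a $B$-instrument with $d(\ba_1,\bb_1)\leq\eps$.

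Second, choose $r\in(0,1)$ so small that $d(\alpha_r(\ba_1),\bb_1)\leq2\eps$. Let $L$ and $\theta$ be the constants given by Proposition~\ref{prop: decay} for $\ba_1$ and $r$.

Third, choose $\eps'\in(0,\eps]$ with $L(\eps')^\theta\leq\eps$. By Proposition~\ref{prop: gap}, there is an $\eps'$-model $\ba_2$ of $B$ with $\|\cT^{(1)}_{\ba_2}\|\leq\eps'$.

Proposition~\ref{prop: decay} now gives a constant $C$ such that
$$\max_{n\leq k,l\leq2n}Q\big((\ba_2^*\ba_2)^l\alpha_r(\ba_1^*\ba_1)^k\big)\leq(Cn^4+1)\,9^{-17n}\qquad(n\geq1).$$
So Proposition~\ref{prop: rigidity} applies to the instruments $\alpha_r(\ba_1)$ and $\ba_2$. It yields $t>0$ with $\|\Phi_t(b)\|_2\geq1/2$ for all $b\in\cU(B)$, contradicting Lemma~\ref{lem: nonrigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
A Cartan subalgebra $B\subset M$ satisfies $B\prec_MA$ by Theorem~\ref{thm: regular}. It is then unitarily conjugate to $A$ by Theorem~\ref{thm: popa}.
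\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: applications}]
Amplification is a bijection between unitary conjugacy classes of Cartan subalgebras of $M$ and of $M^t$; see \cite[Section 1]{Pop06a}. So $A^t$ is the unique Cartan subalgebra of $M^t$ up to unitary conjugacy. Isomorphic Cartan inclusions have isomorphic equivalence relations, and isomorphic equivalence relations have isomorphic von Neumann algebras \cite{Sin55, FM77}. This gives (1) and the first assertions of (2) and (3).

The rest of (2) follows from Gaboriau's formulas $\beta_n^{(2)}(\cR)=\beta_n^{(2)}(\Gamma)$ and $\beta_n^{(2)}(\cR^t)=t^{-1}\beta_n^{(2)}(\cR)$ \cite{Gab02}.

In each of the three cases listed in (3), the action is known to be OE-superrigid. In the first two it is cocycle superrigid for countable target groups, by \cite{TD20} and \cite{PS12} respectively, and for i.c.c.\ groups this implies OE-superrigidity \cite[Theorem 5.6]{Pop07}. The third case is \cite[Theorem 1.4]{Din22}.
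\end{proof}

\end{document}
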